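\documentclass{amsart}
\usepackage{amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand\CC{{\mathbf C}}
\newcommand\DD{{\mathbf D}}
\newcommand\spr[1]{\langle#1\rangle}
\newcommand\hol{_{\text{hol}}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand\pOm{{\partial\Omega}}
\newcommand\oOm{{\overline{\Omega}}}
\newcommand\dbar{\overline\partial}
\newcommand\dist{\operatorname{dist}}
\newcommand\tr{\operatorname{tr}}
\newcommand\mult{\operatorname{mult}}
\newcommand\hh{\mathfrak h}
\newcommand\mm{\mathfrak m}
\newcommand\GG{\mathcal G}
\newcommand\OO{\mathcal O}
\newcommand\II{\mathcal I}
\newcommand\NN{\mathcal N}
\newcommand\VV{\mathcal V}
\newcommand\wt{\widetilde}

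\allowdisplaybreaks[4]

\begin{document}

\title[Balanced metrics]{Balanced metrics on strictly pseudoconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every bounded strictly pseudoconvex domain in $\CC^n$ with smooth
boundary carries, for every $\alpha>n$, a complete balanced metric whose weight
vanishes like the $\alpha$-th power of the distance to the boundary. This is
the existence part of a conjecture of Engli\v s. More precisely, the Dirichlet
problem for balanced metrics is uniquely solvable, in a natural class, for
arbitrary smooth boundary data. No symmetry of the domain is assumed, and
$\alpha$ need not be large.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}
Let $\Omega\subset\CC^n$, $n\ge1$, be a domain and $\Phi$ a smooth strictly
plurisubharmonic function on it. Put $\omega=dd^c\Phi$, where
$dd^c=\frac i{2\pi}\partial\dbar$, and denote by $K_\Phi$ the reproducing
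kernel of the weighted Bergman space $L^2\hol(\Omega,e^{-\Phi}\omega^n/n!)$.
The potential $\Phi$, and also the K\"ahler metric $\omega$, is said to be
\emph{balanced} if there is a constant $c>0$ such that
\begin{equation}
 K_\Phi(z,z)=c\,e^{\Phi(z)}\qquad\forall z\in\Omega. \label{bal}
\end{equation}
The basic example is $\Phi=\alpha\log\frac1{1-|z|^2}$, $\alpha>n$, on the unit
ball, for which $c$ equals
\begin{equation}
 c_\alpha:=\prod_{j=1}^n\Big(1-\frac j\alpha\Big)\in(0,1). \label{calpha}
\end{equation}

The condition \eqref{bal} comes from quantization, see Berezin \cite{Ber},
Rawnsley \cite{Raw}, and Cahen, Gutt and Rawnsley \cite{CGR}. Its analogue for
line bundles over compact manifolds is well understood. By Zhang \cite{Zh} and
Luo \cite{Luo}, solvability is governed by Chow stability, and Donaldson
\cite{Don} showed that all high powers of the bundle admit balanced metrics if
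its class contains a metric of constant scalar curvature and the automorphism
group is discrete.

On a domain the Bergman space has infinite dimension, and the known solutions
all rely on symmetry. They include the invariant metrics on homogeneous domains
and explicit metrics on some Hartogs domains \cite{FT}, \cite{BFT}. J.~Sun and
S.~Sun \cite{SS} solved a related rotation-invariant problem on $\CC$, with a
fixed volume form, by a gradient flow in a Hilbert space. Engli\v s \cite{E1}
conjectured that if $\Omega$ is bounded, strictly pseudoconvex and has smooth
boundary, then for each $\alpha>n$ there is one and only one balanced metric with
\begin{equation}
 e^{-\Phi(z)}\asymp\dist(z,\pOm)^\alpha. \label{growth}
\end{equation}
Existence, and uniqueness even on the disc, are listed as open in \cite{BEY1}.
For radial potentials with regular boundary behavior, uniqueness results on the
disc were obtained by Greco and Loi \cite{GL} (for a variant with Euclidean
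volume) and Engli\v s \cite{E3}, and a nonexistence result on the unit ball of
the Kepler manifold by Bommier-Hato, Engli\v s and Youssfi \cite{BEY2}. As far
as we know, existence has not been established, for any value of $\alpha$, on
any domain covered by the conjecture that is not biholomorphic to the ball.

In this paper we prove existence in full generality, and we identify the data
that determine the solution. From now on $\Omega\subset\CC^n$ is a bounded
strictly pseudoconvex domain with $C^\infty$ boundary,
$\rho\in C^\infty(\oOm)$ is a defining function which is positive in~$\Omega$,
$dV$ is the Lebesgue measure, and $\alpha>n$ is real.

\begin{theorem}\label{A}
For every real $\varphi\in C^\infty(\pOm)$ there is exactly one balanced
potential on $\Omega$ that can be written as
\begin{equation}
 \Phi=\alpha\log\frac1\rho+v+u,\qquad v\in C^\infty(\oOm),\quad v|_\pOm=\varphi,
 \label{class}
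\end{equation}
with $u$ bounded and $\int_\Omega u^2\rho^{-n-1}\,dV<\infty$. Its constant in
\eqref{bal} is $c_\alpha$, the function $\Phi+\alpha\log\rho$ extends
continuously to $\oOm$ with boundary values $\varphi$, and the metric
$dd^c\Phi$ is complete.
\end{theorem}

\begin{corollary}\label{B}
A complete balanced metric satisfying \eqref{growth} exists for every $\Omega$
and every $\alpha>n$. If $n\ge2$, distinct data $\varphi$ that agree on a
nonempty open subset of $\pOm$ give distinct metrics.
\end{corollary}

Thus for $n\ge2$ the uniqueness part of the conjecture has to be amended by
prescribing boundary values. A biholomorphically invariant choice of these is
given in Section~\ref{sec71}. The uniqueness in Theorem~\ref{A} rests on the
following statement, in which no regularity at the boundary is assumed.

\begin{theorem}\label{C}
If $\Phi$ and $\Psi$ are balanced potentials satisfying \eqref{growth} and
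$\int_\Omega(\Phi-\Psi)^2\rho^{-n-1}\,dV<\infty$, then $\Phi=\Psi$.
\end{theorem}

\begin{corollary}\label{D}
Let $\Phi$ be a balanced potential on the unit disc $\DD$, not necessarily
radial. If $\Phi+\alpha\log(1-|z|^2)$ is H\"older continuous on $\overline\DD$
with an exponent greater than~$\frac12$, then
$dd^c\Phi=\alpha\,dd^c\log\frac1{1-|z|^2}$.
\end{corollary}

The proof of existence starts by solving \eqref{bal} to finite order at the
boundary, as Fefferman \cite{F2} did for the Monge--Amp\`ere equation. The
outcome is a map of $\Omega$ into $\ell^2$ which is balanced up to a
Hilbert--Schmidt operator. This error is in no sense small. We remove it by the
gradient flow of Donaldson's moment map \cite{Don}, \cite{Fine}, now on a group
of Hilbert--Schmidt perturbations of the identity. The main work is to show
that the flow stays bounded, which amounts to a uniform Chow stability in
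infinite dimensions. Two facts are responsible for it. One is that $\log\rho$
has bounded gradient in a complete K\"ahler metric, as exploited by Donnelly
and Fefferman \cite{DF}. The other is Lech's inequality \cite{Lech} between the
multiplicity and the colength of an ideal, combined with $c_\alpha<1$. The
relevance of Lech's inequality to Chow stability goes back to Mumford~\cite{Mum}.

Section~\ref{sec2} sets up the notation, and Section~\ref{sec3} constructs the
approximate solution. The main estimates are in Section~\ref{sec4}. Existence
is proved in Section~\ref{sec5}, uniqueness and the corollaries in
Section~\ref{sec6}. Section~\ref{sec7} discusses invariance and what remains open.

\begin{remark*}
Our $\Phi$ is $n+1$ times the potential used in \cite{BEY2}. Constant factors
in $dd^c$ and in the volume form affect only the value of $c$ in \eqref{bal}.
\qed\end{remark*}

\section{Preliminaries}\label{sec2}
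A change of the defining function adds an element of $C^\infty(\oOm)$ to
$\log\rho$, so we may assume that $-\rho$ is strictly plurisubharmonic on
$\oOm$. Put $\Phi_*=\log\frac1\rho$. Then
\begin{equation}
 \omega_*:=dd^c\Phi_*=\rho^{-1}dd^c(-\rho)+d\Phi_*\wedge d^c\Phi_*
 \ge d\Phi_*\wedge d^c\Phi_* \label{self}
\end{equation}
is a complete K\"ahler metric with $\omega_*^n\asymp\rho^{-n-1}dV$; its volume
is infinite. Norms of tensors, distances and the spaces $L^p$ refer to
$\omega_*$. Note that $|d\rho|=O(\rho)$, and that $|d\psi|=O(\rho^{1/2})$,
$|dd^c\psi|=O(\rho)$ for $\psi\in C^\infty(\oOm)$. Integrations by parts are
justified by Gaffney's theorem \cite{Gaf}: $\int_\Omega d\gamma=0$ whenever
$\gamma$ and $d\gamma$ are in~$L^1$. From now on $c=c_\alpha$.

We use two known facts about the geometry of $\Omega$, both classical for $n=1$.
\begin{itemize}
\item[(G1)] There is a K\"ahler--Einstein metric of negative Ricci curvature
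and bounded geometry which is uniformly equivalent to $\omega_*$ \cite{CY}.
\item[(G2)] There is $R_0$ such that for each $p\in\Omega$ one can find an
injective holomorphic map $\zeta_p:\Omega\to\CC^n$ with $\zeta_p(p)=0$ and
$B_2\subset\zeta_p(\Omega)\subset B_{R_0}$, where $B_r=\{|\zeta|<r\}$
\cite{DGZ}. In the coordinates $\zeta_p$, the metric $\omega_*$ is equivalent on
$B_1$ to the Euclidean one, uniformly in $p$ (by (G1) and \cite[Theorem~2]{Ye}).
\end{itemize}
We call $\zeta_p^{-1}(B_1)$ the \emph{chart at} $p$. By \eqref{self},
$\rho\asymp\rho(p)$ on it, uniformly in $p$.

Throughout the paper
$$ N(x):=\frac{x^2}{1+|x|}. $$
This function is comparable to $\min(x^2,|x|)$. Treating $x\le1$ and $x\ge1$
separately, one sees that for all $\epsilon,b>0$
\begin{equation}
 xy\le\epsilon y^2+C_{\epsilon,b}N(x)\qquad\text{if }x\ge0,\ 0\le y\le b.
 \label{young}
\end{equation}

\begin{lemma}\label{poinc}
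Let $u$ be a smooth real function and $X$ a smooth vector field of type $(1,0)$
such that $u,du,X,\dbar X\in L^2$. Then, with $C$ independent of $u$ and $X$,
$$ \int N(u)\,\omega_*^n\le C\int N(|du|)\,\omega_*^n,\qquad
 \int N(|X|)\,\omega_*^n\le C\int N(|\dbar X|)\,\omega_*^n. $$
\end{lemma}

\begin{proof}
By \eqref{self},
$$ \int N(u)\,\omega_*^n=-\int N'(u)\,du\wedge d^c\Phi_*\wedge\omega_*^{n-1}
 \le C\int|N'(u)|\,|du|\,\omega_*^n . $$
As $|N'|\le1$ and $N'^2\le4N$, the first inequality follows from \eqref{young}.

For the second we may use the metric in (G1). On vector fields of type $(1,0)$
the Bochner formula reads $2\dbar^*\dbar=\nabla^*\nabla+\kappa$ with a constant
$\kappa>0$. Put $W=X/(1+|X|)$, $U=2(\nabla^*\nabla+\kappa)^{-1}W$ and
$Y=\dbar U$. Then $\dbar^*Y=W$ and
$\|Y\|_{L^2}^2\le C\|W\|_{L^2}^2\le C\int N(|X|)$. Kato's inequality \cite{HSU}
gives $|U|\le2(d^*d+\kappa)^{-1}|W|\le2/\kappa$. By interior elliptic estimates
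and bounded geometry, $|Y|\le C$. Since the metric is complete, \eqref{young} yields
$$ \int N(|X|)=\spr{X,W}_{L^2}=\spr{\dbar X,Y}_{L^2}
 \le C\epsilon\int N(|X|)+C_\epsilon\int N(|\dbar X|), $$
and it remains to take $\epsilon$ small.
\end{proof}

We now restate \eqref{bal} in terms of maps into a Hilbert space. For a
holomorphic map $F:\Omega\to\ell^2\setminus\{0\}$ and $\xi\in\ell^2$, write
$$ \Phi_F=\log\|F\|^2,\qquad\omega_F=dd^c\Phi_F,\qquad
 d\mu_F=c\,\frac{\omega_F^n}{n!},\qquad f_\xi=\spr{F,\xi}. $$
Call $F$ \emph{admissible} if $\|F\|^2\asymp\rho^{-\alpha}$,
$\omega_F\asymp\omega_*$, and $\xi\mapsto f_\xi$ is a conjugate-linear
topological isomorphism of $\ell^2$ onto
$\mathcal A:=L^2\hol(\Omega,\rho^{\alpha-n-1}dV)$. When an admissible $F$ is
given, $C$ and $\kappa$ denote positive constants which, unless the context says
otherwise, depend only on $\Omega,\rho,\alpha$ and the bounds in these three
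conditions.

Let $F$ be admissible and $p\in\Omega$. Put $e_0=F(p)/\|F(p)\|$, and complete
it to an orthonormal basis $e_0,\dots,e_n$ of the span of
$F(p),\partial_1F(p),\dots,\partial_nF(p)$, measurably in~$p$. Let $\Pi$ be the
orthogonal projection onto this span, $\Pi^\perp=I-\Pi$, and $P$ the orthogonal
projection onto $\CC e_0$. For a bounded operator $A$ and $a\in L^\infty$, set
$$ \wt A=\spr{Ae_0,e_0},\qquad T_a=\int aP\,d\mu_F,\qquad M(F)=T_1 , $$
the integral being taken in the weak sense. Thus
$\spr{M(F)\xi,\xi}=\int|f_\xi|^2e^{-\Phi_F}d\mu_F$, so that
$C^{-1}I\le M(F)\le CI$, and $\tr(SM(F))=\int\wt S\,d\mu_F$ for $S$ of trace
class. If $M(F)=I$, the components of $F$ form an orthonormal basis of
$L^2\hol(\Omega,e^{-\Phi_F}d\mu_F)$. Hence
\begin{equation}
 M(F)=I\quad\Longrightarrow\quad\Phi_F\text{ is balanced, with the constant }c_\alpha.
 \label{MI}
\end{equation}

The complex Hessian of $\Phi_F$ in the direction $X$ is
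$\|F\wedge XF\|^2/\|F\|^4$, and its determinant is
$\|F\wedge\partial_1F\wedge\dots\wedge\partial_nF\|^2/\|F\|^{2n+2}$. So for a
bounded operator $g$ such that $gF$ has no zeros,
\begin{equation}
 \omega_{gF}\le\frac{\|g\|^4\|F\|^4}{\|gF\|^4}\,\omega_F,\qquad
 d\mu_{gF}=\frac{\|ge_0\wedge\dots\wedge ge_n\|^2}{\|ge_0\|^{2n+2}}\,d\mu_F ;
 \label{transf}
\end{equation}
the first formula does not require admissibility. In particular, if $g$ is
invertible then $gF$ is admissible, with bounds controlled by $\|g\|$ and
$\|g^{-1}\|$, and
\begin{equation}
 M(gF)=g\,T_{a_g}\,g^*,\qquad
 a_g:=\frac{\|ge_0\wedge\dots\wedge ge_n\|^2}{\|ge_0\|^{2n+4}}. \label{Mg}
\end{equation}

The functions $z_i=\spr{F,e_i}/\spr{F,e_0}$, $1\le i\le n$, with $e_i$ frozen
at $p$, are coordinates near $p$ in which
\begin{equation}
 \frac F{\spr{F,e_0}}=e_0+\sum_iz_ie_i+\frac12\sum_{i,j}z_iz_je_{ij}+O(|z|^3),
 \qquad\Pi e_{ij}=0. \label{normal}
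\end{equation}
They are normal coordinates for $\omega_F$. For $A$ self-adjoint, let $X_A$ be
the vector field of type $(1,0)$ obtained from $\dbar\wt A$ by raising the
index with $\omega_F$. From \eqref{normal} we read off that at~$p$
\begin{equation}
 \dbar_j\wt A=\spr{Ae_0,e_j},\qquad
 \partial_i\dbar_j\wt A=\spr{Ae_i,e_j}-\delta_{ij}\wt A,\qquad
 \dbar_iX_A^j=\spr{Ae_0,e_{ij}}. \label{deriv}
\end{equation}

\begin{lemma}\label{jets}
For $S\ge0$ of trace class, let $S^\sharp(p)=\int_{D(p)}\wt S\,d\mu_F$, where
$D(p)$ is the metric ball of radius $1$ about $p$. Then
$\int S^\sharp d\mu_F\le C\tr S$ and $S^\sharp\to0$ at $\pOm$. If $y$ is one of
the vectors $e_0,e_i,e_{ij}$ at $p$, then $\|y\|\le C$ and
$\spr{Sy,y}\le CS^\sharp(p)$.
\end{lemma}

\begin{proof}
The assertions on $S^\sharp$ follow from $\int\wt S\,d\mu_F\le C\tr S$,
$\mu_F(D(p))\le C$, Fubini's theorem and completeness. On the chart at $p$ we
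have $\|F\|\asymp\|F(p)\|$. By Cauchy's estimates, $F/\spr{F,e_0}$ is therefore
uniformly bounded on a smaller ball of fixed radius. As
$\omega_F\asymp\omega_*$, the differential of $z$ at $p$ has a uniformly bounded
inverse. So the $z_i$ are coordinates on a ball $\{|z|<\kappa\}\subset D(p)$ on
which $dV(z)\asymp d\mu_F$. Cauchy's estimates in these coordinates give
$|\spr{y,\xi}|^2\le C\int_{D(p)}|f_\xi|^2e^{-\Phi_F}d\mu_F$ for all $\xi$. This
bounds $\|y\|$, and summation over the eigenvectors of $S$ gives the rest.
\end{proof}

Let $\|\cdot\|_2$ be the Hilbert--Schmidt norm, $\hh$ the space of self-adjoint
Hilbert--Schmidt operators, and $\GG$ the group of invertible $g$ with
$\|g-I\|_2<\infty$. Lemma~\ref{jets} for $S=A^2$ and $S=|A|$, together with
\eqref{deriv}, has the following consequences.
\begin{itemize}
\item[(B1)] For $A\in\hh$, each of $\|Ae_i\|$, $\wt A$, $d\wt A$, $dd^c\wt A$,
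$\dbar X_A$ has $L^2$ norm at most $C\|A\|_2$, is bounded by $C\|A\|$, and tends
to zero at $\pOm$.
\item[(B2)] If $A\in\hh$ has finite rank, then $\wt A,d\wt A,dd^c\wt A\in L^1$.
\item[(B3)] $\|T_a\|_2\le C\|a\|_{L^2}$ for real $a\in L^2\cap L^\infty$, because
$\tr(AT_a)=\int a\wt A\,d\mu_F$ for $A$ of finite rank.
\end{itemize}
For $A,B\in\hh$ define the symmetric, positive semidefinite form
$$ H_F(A,B):=\int\Re\spr{\Pi^\perp Ae_0,\Pi^\perp Be_0}\,d\mu_F . $$
Formula \eqref{hess} below is standard on compact manifolds \cite{PS}, \cite{Fine}.

\begin{lemma}\label{var}
The map $g\mapsto M(gF)-M(F)$ is smooth from $\GG$ to $\hh$. It is bounded,
together with its derivative, on sets where $\|g-I\|_2+\|g^{-1}\|$ is bounded.
For $A,B\in\hh$,
\begin{equation}
 \frac d{dt}\tr\big(B\,[M(e^{tA/2}F)-M(F)]\big)=H_{e^{tA/2}F}(A,B). \label{hess}
\end{equation}
\end{lemma}

\begin{proof}
By (B1), $m_{ij}=\spr{(g^*g-I)e_i,e_j}$, $0\le i,j\le n$, are continuous
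polynomial maps of $g-I$ into the Banach algebra $L^2\cap L^\infty$. We have
$a_g=\det[\delta_{ij}+m_{ij}]/(1+m_{00})^{n+2}$ and
$1+m_{00}\ge\|g^{-1}\|^{-2}$. So $g\mapsto a_g-1\in L^2\cap L^\infty$ is smooth,
with bounds as stated. The first two assertions now follow from (B3) and
$M(gF)=gT_{a_g-1}g^*+gM(F)g^*$.

It is enough to check \eqref{hess} at $t=0$. There, by \eqref{deriv}, the
derivative of $a_g$ along $g=e^{tA/2}$ is
$\tr(A\Pi)-(n+2)\wt A=\Delta\wt A-\wt A$, where
$\Delta=\tr_{\omega_F}dd^c$. By \eqref{Mg}, the left-hand side of \eqref{hess} is
$$ \int\big(\Re\spr{Ae_0,Be_0}-\wt A\wt B+\wt B\Delta\wt A\big)\,d\mu_F . $$
Integration by parts replaces $\wt B\Delta\wt A$ by
$-\Re\sum_{j=1}^n\spr{Ae_0,e_j}\spr{e_j,Be_0}$, and we get $H_F(A,B)$.
\end{proof}

\section{The approximate solution}\label{sec3}
Let $\rho(z,y)\in C^\infty(\oOm\times\oOm)$ be an almost sesquianalytic
extension of $\rho$, chosen as usual so that
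\begin{equation}
 2\Re\rho(z,y)\ge\rho(z)+\rho(y)+\kappa|z-y|^2. \label{ext}
\end{equation}
Let $J[\rho]=\rho^{n+1}\det[\partial_j\dbar_k\log\frac1\rho]$ be the
Monge--Amp\`ere determinant. It is smooth on $\oOm$ and positive on $\pOm$, and
$J[e^\psi\rho]=e^{(n+1)\psi}J[\rho]$ on $\pOm$ for real $\psi\in C^\infty(\oOm)$.

We need Engli\v s's extension \cite{E2} of Fefferman's expansion \cite{F1}. Let
$w=\rho^{\alpha-n-1}e^h$ with real $h\in C^\infty(\oOm)$. Then the reproducing
kernel of $L^2\hol(\Omega,w\,dV)$ has the form
\begin{equation}
 K_w(z,y)=\frac{a(z,y)}{\rho(z,y)^\alpha}+b(z,y)\log\rho(z,y)+b'(z,y),
 \qquad a,b,b'\in C^\infty(\oOm\times\oOm), \label{feff}
\end{equation}
where
\begin{equation}
 a(x,x)=\frac{\Gamma(\alpha)}{\pi^n\Gamma(\alpha-n)}\,J[\rho](x)\,e^{-h(x)}
 \qquad\text{for }x\in\pOm. \label{lead}
\end{equation}

\begin{lemma}\label{berezin}
Let $w$ be as above, $\chi\in C(\oOm)$ and $0\le k<\alpha$. Then, as $z\to\pOm$,
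$$ \int\chi\rho^k|K_w(z,\cdot)|^2w\,dV=\big(b_k\chi(z)+o(1)\big)\rho(z)^kK_w(z,z), $$
where $b_k=\Gamma(\alpha-k)\Gamma(\alpha-n+k)/(\Gamma(\alpha)\Gamma(\alpha-n))$.
\end{lemma}

\begin{proof}
Let $z\to x\in\pOm$ and $\delta=\rho(z)$. By \eqref{feff}, the function
$|\rho(z,y)|^{2\alpha}|K_w(z,y)|^2$ is continuous on $\oOm\times\oOm$ and
positive at $(x,x)$. The points $y$ outside a small fixed neighborhood of $x$
contribute $O(1)$ to the integral. Inside it we use the coordinates
$$ r=\rho(y)/\delta,\qquad\tau=2\Im\rho(z,y)/\delta,\qquad
 \eta=\pi_x(y-z)/\sqrt\delta, $$
where $\pi_x$ is the orthogonal projection onto the complex tangent space at $x$.
The Jacobian is $\delta^{n+1}$ times a positive continuous function of $(z,y)$.
For fixed $(r,\tau,\eta)$, Taylor's formula gives
$2\rho(z,y)/\delta\to1+r+L_x(\eta)+i\tau$, with $L_x$ the Levi form of $-\rho$.
By \eqref{ext}, $|\rho(z,y)|/\delta\ge\kappa(1+r+|\eta|^2+|\tau|)$. We apply
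dominated convergence and integrate out $\tau$ and $\eta$ by homogeneity. It
follows that $\delta^{\alpha-k}$ times our integral tends to
$$ \chi(x)C(x)\int_0^\infty\frac{r^{\alpha-n-1+k}\,dr}{(1+r)^{2\alpha-n}}
 =\chi(x)C(x)\frac{\Gamma(\alpha-n+k)\Gamma(\alpha-k)}{\Gamma(2\alpha-n)}, $$
with $C(x)>0$ independent of $k$ and $\chi$. For $k=0$ and $\chi=1$ the integral
is $K_w(z,z)$. Taking the quotient proves the lemma.
\end{proof}

Let $\VV$ be the set of real $v\in C^\infty(\oOm)$ for which
$\Phi^v:=\alpha\Phi_*+v$ is strictly plurisubharmonic in $\Omega$. Every real
$v\in C^\infty(\oOm)$ agrees near $\pOm$ with an element of $\VV$. Indeed,
$|dd^c\Phi^v-\alpha\omega_*|=O(\rho)$, so one can take a regularized maximum of
$\Phi^v$ and $|z|^2+C$ with $C$ large.

\begin{proposition}\label{formal}
For $v\in\VV$ there is $E[v]\in C^\infty(\oOm)$, vanishing on $\pOm$, such that
\begin{equation}
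 \log K_{\Phi^v}(z,z)=\log c+\Phi^v+E[v]+r_v,\qquad|r_v|+|dd^cr_v|=O(\rho^n).
 \label{Ev}
\end{equation}
If $v'=v+\rho^k\psi\in\VV$, where $\psi\in C^\infty(\oOm)$ and
$k\in\{1,\dots,n-1\}$, then
\begin{equation}
 E[v']=E[v]-\gamma_k\rho^k\psi+O(\rho^{k+1}) \label{indicial}
\end{equation}
with a constant $\gamma_k>0$ depending only on $k,n,\alpha$.
\end{proposition}

\begin{proof}
We have $e^{-\Phi^v}(dd^c\Phi^v)^n/n!=w\,dV$, where
$w=(\alpha/\pi)^n\rho_v^{\alpha-n-1}J[\rho_v]$ and $\rho_v=e^{-v/\alpha}\rho$.
This is a weight of the above type, and $e^h=(\alpha/\pi)^ne^{-v}J[\rho]$ on
$\pOm$. So \eqref{lead} gives $a=ce^v$ on $\pOm$. Take
$E[v]=\log(a/c)-v$ near $\pOm$. Then
$r_v=\log(1+\rho^\alpha(b\log\rho+b')/a)$ there, and \eqref{Ev} holds because
$\alpha>n$.

Let $w'$ be the weight belonging to $v'$. We have
$dd^c\rho^k=\rho^k(k^2d\Phi_*\wedge d^c\Phi_*-k\omega_*)$, and the trace of
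$d\Phi_*\wedge d^c\Phi_*$ with respect to $\omega_*$ tends to $1$ at $\pOm$.
Hence $dd^c(\rho^k\psi)$ is $O(\rho^k)$, and its trace with respect to
$dd^c\Phi^v$ is $\alpha^{-1}k(k-n)\rho^k\psi+o(\rho^k)$. Therefore
$$ w'-w=-\chi\rho^kw,\qquad\chi\in C(\oOm),\qquad
 \chi=\Big(1+\frac{k(n-k)}\alpha\Big)\psi\ \text{ on }\pOm. $$
Now $K_w(z,z)$ is the maximum of $2\Re f(z)-\int|f|^2w\,dV$ over
$f\in\mathcal A$, and likewise for $w'$. Using each kernel as a competitor in the
other problem, we get
$$ \int(w-w')|K_w(z,\cdot)|^2dV\le K_{w'}(z,z)-K_w(z,z)
 \le\int(w-w')|K_{w'}(z,\cdot)|^2dV. $$
Both $w'/w$ and $K_{w'}(z,z)/K_w(z,z)$ tend to $1$ at $\pOm$. So
Lemma~\ref{berezin} gives
$\log K_{w'}-\log K_w=b_k\chi\rho^k+o(\rho^k)$ on the diagonal. As $E[v]$ and
$E[v']$ are smooth, \eqref{indicial} follows with
$\gamma_k=1-b_k(1+k(n-k)/\alpha)$. This number is positive, since
\[ \frac1{b_k}=\prod_{j=1}^k\Big(1+\frac{n-k}{\alpha-n+k-j}\Big)
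 >1+\frac{k(n-k)}\alpha. \qedhere \]
\end{proof}

\begin{corollary}\label{approx}
For every real $\varphi\in C^\infty(\pOm)$ there are $v_0\in\VV$ with
$v_0|_\pOm=\varphi$ and $E[v_0]=O(\rho^n)$, and an admissible map $F$, such that
$\Phi_F=\Phi^{v_0}+O(\rho^n)$ and $M(F)-I\in\hh$.
\end{corollary}

\begin{proof}
Start with any extension of $\varphi$ in $\VV$. For $k=1,\dots,n-1$ in turn,
remove the term of order $\rho^k$ from $E$ by \eqref{indicial}, modifying the
function on a compact set so as to stay in $\VV$. This produces $v_0$. Let $w$
be its weight, and let the components of $F$ be an orthonormal basis of
$L^2\hol(\Omega,cw\,dV)=\mathcal A$. By \eqref{Ev}, $\Phi_F-\Phi^{v_0}$ and
$dd^c(\Phi_F-\Phi^{v_0})$ are $O(\rho^n)$. Also $\omega_F>0$ in $\Omega$, because
$\mathcal A$ contains the polynomials. So $F$ is admissible, and
$cw\,dV=(1+a)e^{-\Phi_F}d\mu_F$ with $a=O(\rho^n)$. Thus $I=M(F)+T_a$. Since
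$\rho^n\in L^2$, (B3) shows that $T_a\in\hh$.
\end{proof}

\section{Three estimates}\label{sec4}
In this section $F$ is a fixed admissible map. The first estimate is a nonlinear
lower bound for $H$. The idea of bounding $H$ from below through $\dbar X_A$ is
taken from the compact case \cite{Don}, \cite{PS}. What matters here is that $A$
need not be bounded below by any fixed constant.

\begin{proposition}\label{orlicz}
If $A\in\hh$ and $A\le I$, then
\begin{equation}
 \int_0^1H_{e^{tA/2}F}(A,A)\,dt\ge\kappa\tr N(A). \label{orl}
\end{equation}
Moreover, $H_F(A,A)\ge\kappa\|A\|_2^2$ for all $A\in\hh$.
\end{proposition}

\begin{proof}
The last assertion follows by applying \eqref{orl} to $sA$, dividing by $s^2$
and letting $s\to0$. To prove \eqref{orl}, put $\NN=\tr N(A)$ and
$S=(-A-I)_+$. The operator $S$ has finite rank, commutes with $A$, and satisfies
$A\ge-I-S$ and $\tr S\le\NN$. Let $\mathbf S\ge0$ be its extension to
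$\bigwedge^{n+2}\ell^2$ as a derivation. Write
$$ \mathbf e=e_0\wedge\dots\wedge e_n,\qquad\eta=Ae_0\wedge\mathbf e,\qquad
 q=\spr{(I+\mathbf S)^{-1}\eta,\eta},\qquad Q=\int q\,d\mu_F . $$
Note that $\|\Pi^\perp Ae_0\|=\|\eta\|$. We apply this to $gF$, where
$g=e^{tA/2}$ and $0\le t\le1$. As $g$ commutes with $A$, \eqref{transf} gives
$$ H_{gF}(A,A)=\int\frac{\|(\bigwedge^{n+2}g)\eta\|^2}{\|ge_0\|^{2n+4}}\,d\mu_F
 \ge e^{-2(n+2)}\int\spr{e^{-t\mathbf S}\eta,\eta}\,d\mu_F . $$
Since $\int_0^1e^{-ts}dt\ge1/(1+s)$ for $s\ge0$, the left-hand side of
\eqref{orl} is at least $e^{-2(n+2)}Q$. We have to show that $\NN\le CQ$.

For $y\in\ell^2$ and $y'=\Pi^\perp y$ we have
$\spr{\Pi^\perp Ae_0,y}=\spr{\eta,y'\wedge\mathbf e}$ and
$$ \spr{(I+\mathbf S)(y'\wedge\mathbf e),y'\wedge\mathbf e}
 =\|y'\|^2(1+\tr S\Pi)+\spr{Sy',y'}. $$
Here $\spr{Sy',y'}\le2\spr{Sy,y}+2\|y\|^2\tr S\Pi$, and $\tr S\Pi\le CS^\sharp$
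by Lemma~\ref{jets}. The Cauchy--Schwarz inequality therefore gives
\begin{equation}
 |\spr{\Pi^\perp Ae_0,y}|^2\le Cq\,\big(\|y\|^2(1+S^\sharp)+\spr{Sy,y}\big).
 \label{cs}
\end{equation}

First take $y=e_{ij}$. By \eqref{deriv} and Lemma~\ref{jets},
$|\dbar X_A|^2\le Cq(1+S^\sharp)$. Considering the cases $S^\sharp\le1$ and
$S^\sharp>1$, we see that $N(|\dbar X_A|)\le C(q+\sqrt{qS^\sharp})$. Now
$\|\Pi Ae_0\|\le C(|\wt A|+|X_A|)$, $|d\wt A|\asymp|X_A|$, and
$\int S^\sharp d\mu_F\le C\NN$. So the two inequalities of Lemma~\ref{poinc},
which apply by (B1), yield
\begin{equation}
 \int N(\|\Pi Ae_0\|)\,d\mu_F\le C\int N(|\dbar X_A|)\,d\mu_F
 \le C\big(Q+\sqrt{Q\NN}\big). \label{tang}
\end{equation}

Next take $y=A(I+|A|)^{-1}e_0$. Then $\|y\|\le1$,
$\int\|y\|^2d\mu_F\le C\NN$, and $\spr{Sy,y}\le\spr{Se_0,e_0}\le CS^\sharp$.
By \eqref{cs}, $\int|\spr{\Pi^\perp Ae_0,y}|\,d\mu_F\le C\sqrt{Q\NN}$.
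Combining this with \eqref{young} and \eqref{tang}, we obtain
\begin{align*}
 C^{-1}\NN&\le\tr\big(N(A)M(F)\big)=\int\spr{Ae_0,y}\,d\mu_F\\
 &\le\int\|\Pi Ae_0\|\,\|y\|\,d\mu_F+C\sqrt{Q\NN}
 \le C\epsilon\NN+C_\epsilon\big(Q+\sqrt{Q\NN}\big).
\end{align*}
For small $\epsilon$ this implies $\NN\le CQ$.
\end{proof}

The second estimate concerns large positive eigenvalues. The differential
inequality in its proof is akin to those for superlevel sets in \cite{NT},
\cite{Kul}.

\begin{proposition}\label{top}
Let $s>0$, let $A\in\hh$ have an eigenvalue $\ge2s$, and let $\Theta$ be the
spectral projection of $A$ for $(s,\infty)$. Then
$\tr(\Theta M(e^{A/2}F))\ge\kappa e^{\kappa s}$.
\end{proposition}

\begin{proof}
Let $G$ be any admissible map, $\xi\in\ell^2$, and
$\sigma=|\spr{G,\xi}|^2/\|G\|^2$. By \eqref{deriv} for an operator of rank one,
\begin{equation}
 \gamma:=dd^c\sigma+\sigma\omega_G\ge0,\qquad d\sigma\wedge d^c\sigma=\sigma\gamma.
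 \label{gamma}
\end{equation}
By (B2), $\sigma$, $d\sigma$ and $\gamma$ are integrable. For
$T=\omega_G^j\wedge\omega_*^{n-1-j}$, \eqref{self} gives
$$ \int\sigma\,\omega_*\wedge T=-\int d\sigma\wedge d^c\Phi_*\wedge T
 \le\Big(\int\gamma\wedge T\Big)^{1/2}\Big(\int\sigma\,\omega_*\wedge T\Big)^{1/2}, $$
while $\int\gamma\wedge T=\int\sigma\,\omega_G\wedge T$. Taking
$j=0,\dots,n-1$, we arrive at
\begin{equation}
 \int\sigma\,\omega_*^n\le\int\sigma\,\omega_G^n . \label{hardy}
\end{equation}
Observe that no constant depending on $G$ appears here.

Now let $G=e^{A/2}F$, let $\xi$ be a unit eigenvector of $A$ with eigenvalue
$\ge2s$, and from here on let $\sigma=|\spr{F,\xi}|^2/\|F\|^2$. Since
$\|\Theta G\|^2\ge e^{2s}\sigma\|F\|^2$ and
$\|(I-\Theta)G\|^2\le e^s\|F\|^2$, we have
$\|\Theta G\|^2/\|G\|^2\ge\theta_s:=\sigma/(\sigma+e^{-s})$. Summing
\eqref{hardy} over an orthonormal basis of the range of $\Theta$, we get
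$$ \tr(\Theta M(G))\ge\frac c{n!}\int\frac{\|\Theta G\|^2}{\|G\|^2}\,\omega_*^n
 \ge\kappa V(s),\qquad V(s):=\int\theta_s\,\omega_F^n . $$

Let $\gamma$ be the form \eqref{gamma} for $F$ and $\xi$, and
$\gamma_s=e^{-s}(\sigma+e^{-s})^{-2}\gamma$. Direct computation shows that
$$ dd^c\log(\sigma+e^{-s})=\gamma_s-\theta_s\omega_F,\qquad
 d\theta_s\wedge d^c\theta_s=\frac{\partial\theta_s}{\partial s}\,\gamma_s . $$
With $T=\omega_F^{n-1}$, the first identity gives $\int\gamma_s\wedge T=V(s)$.
The second one and \eqref{self} then give
$$ V(s)\le C\int\theta_s\,\omega_*\wedge T=-C\int d\theta_s\wedge d^c\Phi_*\wedge T
 \le C\,V(s)^{1/2}V'(s)^{1/2}. $$
So $V'\ge\kappa V$. Finally $V(0)\ge\frac12\int\sigma\,\omega_F^n\ge\kappa$,
because $\sigma\le1$ and $M(F)\ge C^{-1}I$.
\end{proof}

The third estimate concerns large negative eigenvalues. For an integer $m\ge0$
and $L\ge0$ let
$$ \nu(m,L):=\sup\ \tr\big(\Theta M(e^{A/2}F)\big), $$
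the supremum being taken over all orthogonal projections $\Theta$ of rank $m$ and
all self-adjoint $A$ with $A=\Theta A\Theta\le-L\Theta$. It is nonincreasing in~$L$.

We shall use the following local facts. Let $\OO$ be the ring of holomorphic
germs at $0\in\CC^n$ and $\mm$ its maximal ideal. Let
$\II=(h_1,\dots,h_r)\subset\mm$ have finite colength, and let $\mult\II$ be its
Hilbert--Samuel multiplicity. If $\psi$ is plurisubharmonic near $0$ and
$\psi\ge\log\sum|h_j|^2-C$, then
\begin{equation}
 (dd^c\psi)^n(\{0\})\le\Big(dd^c\log\sum|h_j|^2\Big)^n(\{0\})=\mult\II
 \le n!\,\dim\OO/\II . \label{lech}
\end{equation}
The three relations are, in this order, Demailly's comparison theorem \cite{De1},
\cite[Lemma~2.1]{De2}, and Lech's inequality \cite{Lech}.

\begin{proposition}\label{bottom}
We have $\nu(m,L)\le Cm$ for all $m$ and $L$, and
$\lim_{L\to\infty}\nu(m,L)\le c\,m$ for each $m$.
\end{proposition}

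\begin{proof}
\emph{Step 1: the linear bound.} Let $\Theta$, $A$ be as in the definition,
$g=e^{A/2}$, $G=gF$ and $\theta=\wt\Theta=\|\Theta F\|^2/\|F\|^2$. Then
$$ \int\theta\,d\mu_F\le Cm,\qquad\|g\|\le1,\qquad\|ge_0\|^2\ge1-\theta,\qquad
 \|\Theta ge_0\|^2\le e^{-L}\theta . $$
The number $\tr(\Theta M(G))$ is the total mass of the measure
$\|\Theta G\|^2\|G\|^{-2}d\mu_G=\|\Theta ge_0\|^2a_g\,d\mu_F$, and
$a_g\le(1-\theta)^{-n-2}$. So for $0<\delta<1$
\begin{equation}
 \tr(\Theta M(G))\le Cm\,e^{-L}\delta^{-n-2}+\mu_G\{\theta>1-\delta\}.
 \label{split}
\end{equation}
Fix a smooth $\chi:[0,1]\to[0,1]$ equal to $0$ on $[0,\frac14]$ and to $1$ on
$[\frac12,1]$. By (B1), $\chi(\theta)$ has compact support and
$|dd^c\chi(\theta)|\le C$. With $u=\Phi_G-\Phi_F$,
$$ \int\chi(\theta)\,\omega_G^n=\int\chi(\theta)\,\omega_F^n
 +\sum_{j=0}^{n-1}\int u\,dd^c\chi(\theta)\wedge\omega_G^j\wedge\omega_F^{n-1-j}. $$
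On the support of $dd^c\chi(\theta)$ we have $\theta\le\frac12$, hence
$|u|\le\log2$ and, by \eqref{transf}, $\omega_G\le4\omega_F$. It follows that
$\mu_G\{\theta>\frac12\}\le C\mu_F\{\theta\ge\frac14\}\le Cm$. By \eqref{split},
$\nu(m,L)\le Cm$.

\emph{Step 2: concentration points.} Choose $L_k\to\infty$ and corresponding
$\Theta_k$, $A_k$, $G_k$, $\theta_k$ so that $\tr(\Theta_kM(G_k))$ tends to
$\lim_{L\to\infty}\nu(m,L)$. By a \emph{configuration} of size $l\ge0$ we mean a
subsequence together with points $p_k^1,\dots,p_k^l$ such that
$\theta_k(p^i_k)\to1$ for each $i$, and the mutual distances of the points are
bounded below by a positive number independent of~$k$. In the rest of the proof,
constants may depend on the configuration and on the integer $d$ below, but not
on~$k$.

Given a configuration, we transplant a scalar or vector valued holomorphic
function $f$ on $\Omega$ to $B_1$ by
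$$ [f]^i_k:=\rho(p^i_k)^{\alpha/2}\,f\circ\zeta_{p^i_k}^{-1}. $$
The maps $[F]^i_k$ are uniformly bounded. After passing to a subsequence, the
functions $K^i_k:=\|(I-\Theta_k)[F]^i_k\|^2$ therefore converge in
$C^\infty(B_1)$ to functions $K^i$, and $K^i(0)=0$. Let $\II^i\subset\mm$ be the
ideal of all germs $h$ with $|h|^2=O(K^i)$ near $0$. We claim that
\begin{equation}
 \sum_{i=1}^l\dim\OO/\II^i\le m. \label{colength}
\end{equation}

Fix $d\ge1$ and let $J=(\OO/\mm^d)^l$. There are uniformly bounded linear maps
$s_k:J\to\mathcal A$ such that $[s_kj]^i_k\equiv j^i$ modulo $\mm^d$ for all $i$
and all $j=(j^1,\dots,j^l)\in J$. To see this, it suffices to treat the case when
only $j^1$ is nonzero. Start with $f_\xi$, where $\xi$ is the vector $e_0$ at
$p^1_k$. It has bounded norm in $\mathcal A$, and $|[f_\xi]^1_k(0)|$ is bounded
below. By (G2), for each $i\ge2$ some component $h_i$ of $\zeta_{p^i_k}$ has
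modulus bounded below at $p^1_k$; also $|h_i|\le R_0$ and $h_i(p^i_k)=0$.
Multiply $f_\xi$ by $\prod_{i\ge2}h_i^d$, and then by the unique polynomial in
$\zeta_{p^1_k}$ of degree less than $d$ which produces the jet $j^1$. The
coefficients of this polynomial are linear in $j^1$ and are $O(|j^1|)$, as
required.

Write $s_kj=\spr{F,\xi_k(j)}$. The subspace $J_k=\{j:\Theta_k\xi_k(j)=0\}$ has
codimension at most $m$ in $J$. For $j\in J_k$ we have
$s_kj=\spr{(I-\Theta_k)F,\xi_k(j)}$, whence
$|[s_kj]^i_k|^2\le C|j|^2K^i_k$. Along a subsequence the $J_k$ converge to a
subspace $J_\infty$ of codimension at most $m$. By Montel's theorem, for each
$j\in J_\infty$ and each $i$ the jet $j^i$ is represented by a function $h$ on
$B_1$ with $|h|^2\le C|j|^2K^i$. Thus
$\sum_i\dim\OO/(\II^i+\mm^d)\le m$ for every $d$. These dimensions must
stabilize as $d$ grows, so $\mm^d\subset\II^i$ for large $d$ by Nakayama's lemma.
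This proves \eqref{colength}. It shows in particular that $l\le m$, and that $0$
is an isolated zero of each $K^i$.

\emph{Step 3: the sharp bound.} Take a configuration of the largest possible size
$l$, and pass to a subsequence as in Step~2. Let $\epsilon>0$ be so small that
$K^i>0$ on $\overline B_\epsilon\setminus\{0\}$ for all $i$. There is $\delta>0$
such that, for large $k$, the set $\{\theta_k>1-\delta\}$ is contained in
$\bigcup_i\zeta_{p^i_k}^{-1}(B_\epsilon)$, for otherwise we could add one more
point along a subsequence. By \eqref{split},
$$ \lim_{L\to\infty}\nu(m,L)\le\frac c{n!}\sum_{i=1}^l\limsup_{k\to\infty}
 \int_{B_\epsilon}\big(dd^c\log\|[G_k]^i_k\|^2\big)^n . $$
Now $\|[G_k]^i_k\|^2=K^i_k+\|\Theta_k[G_k]^i_k\|^2$, and the holomorphic maps
$\Theta_k[G_k]^i_k$ are $O(e^{-L_k/2})$. So $\|[G_k]^i_k\|^2\to K^i$ in
$C^\infty(B_1)$, and $\log K^i$ is plurisubharmonic. By Stokes' theorem the last
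integrals are integrals over $\partial B_\epsilon$, and hence they converge to
$\int_{B_\epsilon}(dd^c\log K^i)^n$. Letting $\epsilon\to0$ and using
\eqref{lech} and \eqref{colength}, we obtain the bound $cm$.
\end{proof}

\section{Existence}\label{sec5}
Let $F$ be admissible with $M(F)-I\in\hh$. For $A\in\hh$ put
$D(A):=M(e^{A/2}F)-I$, which belongs to $\hh$ by Lemma~\ref{var}. The three
estimates combine into the stability property announced in the Introduction.

\begin{proposition}\label{coerc}
There is $R>0$ such that $\tr(AD(A))>0$ for all $A\in\hh$ with $\|A\|_2\ge R$.
\end{proposition}

\begin{proof}
Suppose not. Then there are $B_k\in\hh$ with $\|B_k\|_2=1$ and $R_k\to\infty$
such that $\tr(B_kD(R_kB_k))\le0$. By \eqref{hess}, the function
$t\mapsto\tr(B_kD(tB_k))$ has the derivative
$h_k(t):=H_{e^{tB_k/2}F}(B_k,B_k)\ge0$. Hence
\begin{equation}
 \tr(B_kD(tB_k))\le0\quad\text{for }0\le t\le R_k,\qquad
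 \int_0^{R_k}h_k(t)\,dt\le C_0:=\|D(0)\|_2. \label{bad}
\end{equation}

\emph{Step 1: the maximum $\beta_k\ge0$ of the spectrum of $B_k$ tends to zero.}
Otherwise $\beta_k\ge2\beta>0$ along a subsequence. The spectral projection
$\Theta_k$ of $B_k$ for $(\beta,\infty)$ has rank at most $\beta^{-2}$. Put
$y_k(t)=\tr(\Theta_kM(e^{tB_k/2}F))$. The definition of $H$ shows that
$H_{e^{tB_k/2}F}(\Theta_k,\Theta_k)\le y_k(t)$. So \eqref{hess} and the
Cauchy--Schwarz inequality give $y_k'\le\sqrt{h_ky_k}$, and by \eqref{bad}
$$ \sqrt{y_k(t)}\le C/\beta+\tfrac12\sqrt{C_0t},\qquad0\le t\le R_k . $$
On the other hand $y_k(t)\ge\kappa e^{\kappa\beta t}$ by Proposition~\ref{top}.
This is impossible for $t=R_k$ and $k$ large.

\emph{Step 2: the eigenvalues converge.} List the nonzero eigenvalues of $B_k$ in
order of decreasing modulus, followed by zeros if there are only finitely many.
Call this sequence $\lambda_k=(\lambda_{k,j})_{j\ge1}$, and let $\xi_{k,j}$ be
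corresponding orthonormal eigenvectors. We may assume that
$\lambda_{k,j}\to\lambda_j$ for each $j$, and $\lambda_j\le0$ by Step~1. Fix
$T>0$. For large $k$ we have $TB_k\le I$ and $T\le R_k$, so
Proposition~\ref{orlicz} gives
$\kappa\tr N(TB_k)\le T\int_0^Th_k\le C_0T$. In other words,
$$ \sum_j\frac{T\lambda_{k,j}^2}{1+T|\lambda_{k,j}|}\le C_1:=\frac{C_0}\kappa . $$
Letting first $k$ and then $T$ tend to infinity, we get
$\sum_j|\lambda_j|\le C_1$. Since $|\lambda_{k,j}|\le j^{-1/2}$, we also get
$\sum_{j\ge T^2}\lambda_{k,j}^2\le2C_1/T$ for large $k$. Hence the sequences
$\lambda_k$ converge in the norm of $\ell^2$ to $\lambda=(\lambda_j)$, and
$1\le\sum_j|\lambda_j|<\infty$.

\emph{Step 3: the contradiction.} For a real sequence $x\in\ell^2$ put
$A_k(x)=\sum_jx_j\spr{\,\cdot\,,\xi_{k,j}}\xi_{k,j}$, so that
$B_k=A_k(\lambda_k)$. For fixed $k$ these operators commute. By \eqref{hess} and
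the symmetry of $H$, there is a smooth function $Z_k$ on real $\ell^2$ with
$$ Z_k(0)=0,\qquad dZ_k(x)\,x'=\tr\big(A_k(x')\,D(A_k(x))\big). $$
By Lemma~\ref{var}, the $Z_k$ are Lipschitz on bounded sets, uniformly in $k$.
By \eqref{bad}, $Z_k(t\lambda_k)\le0$ for $0\le t\le R_k$. Consequently
\begin{equation}
 \limsup_{k\to\infty}Z_k(t\lambda)\le0\qquad\text{for each }t>0. \label{Zneg}
\end{equation}
Join $\lambda$ to $0$ by the path $\lambda^s=(\min(\lambda_j+s,0))_j$,
$0\le s\le1$. It is continuous in $\ell^2$ and piecewise linear away from $s=0$.
Let $m(s)$ be the number of $j$ with $\lambda_j<-s$, let $\Theta_{k,s}$ be the
projection onto the span of the corresponding $\xi_{k,j}$, and let $L(s)>0$ be
the least of the corresponding numbers $-\lambda_j-s$ (or $1$ if $m(s)=0$). Then
$\frac d{ds}A_k(\lambda^s)=\Theta_{k,s}$ for almost all $s$, so
\begin{align*}
 \frac{Z_k(t\lambda)}t
 &=\int_0^1\Big[m(s)-\tr\big(\Theta_{k,s}M(e^{tA_k(\lambda^s)/2}F)\big)\Big]ds\\
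 &\ge\int_0^1\big[m(s)-\nu\big(m(s),tL(s)\big)\big]\,ds .
\end{align*}
The last integral does not depend on $k$, and
$\int_0^1m(s)\,ds=\sum_j|\lambda_j|$ is finite. By Proposition~\ref{bottom} and
dominated convergence, its limit as $t\to\infty$ is at least
$(1-c)\sum_j|\lambda_j|$. This is positive by \eqref{calpha}, contradicting
\eqref{Zneg}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}, existence]
Take $v_0$ and $F$ from Corollary~\ref{approx}, and consider in $\GG$ the
ordinary differential equation
$$ \dot g=-\tfrac12D_t\,g,\qquad D_t:=M(g(t)F)-I,\qquad g(0)=I . $$
It has a local solution by Lemma~\ref{var}, and by \eqref{hess}
\begin{equation}
 \frac d{dt}\|D_t\|_2^2=-2H_{gF}(D_t,D_t)\le0. \label{decay}
\end{equation}
By Gronwall's lemma, $\|g-I\|_2+\|g^{-1}\|$ stays bounded on bounded intervals,
so the solution exists for all $t\ge0$.

Write $g=Ue^{A/2}$ with $U$ unitary and $A=\log(g^*g)\in\hh$. Then
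$D_t=UD(A)U^*$, and $\frac d{dt}e^A=-g^*D_tg=-e^{A/2}D(A)e^{A/2}$. Duhamel's
formula and the cyclicity of the trace give
$$ \frac d{dt}\|A\|_2^2=2\tr\Big(Ae^{-A}\frac d{dt}e^A\Big)=-2\tr\big(AD(A)\big). $$
By Proposition~\ref{coerc}, $\|A\|_2\le R$ for all $t$. Hence
$\|g\|,\|g^{-1}\|\le e^{R/2}$, and the maps $g(t)F$ are admissible with uniform
bounds. Proposition~\ref{orlicz} and \eqref{decay} now show that $\|D_t\|_2$
decays exponentially. So $g(t)$ converges to some $g_\infty\in\GG$, and
$M(g_\infty F)=I$. By \eqref{MI}, $\Phi:=\Phi_{g_\infty F}$ is balanced with the
constant $c_\alpha$. Its metric is equivalent to $\omega_*$, hence complete.

Finally, with $B=g_\infty^*g_\infty-I\in\hh$ we have
$$ \Phi=\alpha\log\frac1\rho+v_0+u,\qquad u=\log(1+\wt B)+O(\rho^n). $$
Since $1+\wt B\ge e^{-R}$, (B1) shows that $u$ lies in $L^2\cap L^\infty$ and
tends to zero at $\pOm$.
\end{proof}

\section{Uniqueness}\label{sec6}
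\begin{lemma}\label{compare}
Let $\Phi$ be balanced with a constant $c_1$, and assume \eqref{growth}. Then
$\Phi=\Phi_F$ for an admissible $F$ with $M(F)=(c/c_1)I$. If $\Psi$ is smooth,
$dd^c\Psi\asymp\omega_*$ and $\Psi-\Phi\in L^2\cap L^\infty$, then there is
$A\in\hh$ such that
\begin{equation}
 c_1\int|f_\xi|^2e^{-\Psi}\frac{(dd^c\Psi)^n}{n!}=\spr{e^{-A}\xi,\xi}
 \quad\forall\xi,\qquad K_\Psi(z,z)=c_1\|e^{A/2}F(z)\|^2. \label{cmp}
\end{equation}
\end{lemma}

\begin{proof}
Let the components of $F$ be an orthonormal basis of the space
$\mathcal H=L^2\hol(\Omega,c_1e^{-\Phi}(dd^c\Phi)^n/n!)$. By \eqref{bal},
$\|F\|^2=e^\Phi\asymp\rho^{-\alpha}$. Cauchy's estimates in the charts give
$\omega_F\le C\omega_*$, so $\mathcal A$ is continuously contained in
$\mathcal H$. Any admissible map $F_0$, such as the one from
Corollary~\ref{approx}, is therefore of the form $gF$ with $g$ bounded. By
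\eqref{transf}, $\omega_*\le C\omega_{F_0}\le C\omega_F$. Hence
$\mathcal H=\mathcal A$ with equivalent norms, and $F$ is admissible. Clearly
$M(F)=(c/c_1)I$.

The integral in \eqref{cmp}, with its factor $c_1$, equals $\spr{M'\xi,\xi}$ for
a bounded, positive and invertible operator $M'$. Put $u=\Psi-\Phi$. Since $u$
and $dd^cu$ are bounded, so is $du$, by the interior gradient estimate in the
charts. We have $(dd^c\Psi)^n-\omega_F^n=dd^cu\wedge T$ with a bounded closed
form $T$. For $B\in\hh$ of finite rank, (B2) allows us to integrate by parts:
$$ \frac{n!}{c_1}\tr\big(B(M'-I)\big)
 =\int\wt B\,(e^{-u}-1)\,\omega_F^n+\int u\,dd^c(\wt Be^{-u})\wedge T . $$
By (B1), the right-hand side is $O(\|B\|_2)$, as $u\in L^2$. Thus $M'-I\in\hh$,
and $M'=e^{-A}$ with $A\in\hh$. The formula for $K_\Psi$ follows by maximizing
$|f_\xi(z)|^2/\spr{e^{-A}\xi,\xi}$ over $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
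Let $c_1,c_2$ be the constants of $\Phi,\Psi$. By the first part of
Lemma~\ref{compare}, $dd^c\Psi\asymp\omega_*$, so the second part applies and
gives $c_2e^\Psi=c_1\|e^{A/2}F\|^2$. By (B1), $\Psi-\Phi$ tends to
$\log(c_1/c_2)$ at $\pOm$. As it belongs to $L^2$ and the volume is infinite,
$c_1=c_2$. Thus $\Psi=\Phi_{e^{A/2}F}$, and \eqref{cmp} says that
$M(e^{A/2}F)=(c/c_1)I=M(F)$. By \eqref{hess},
$\int_0^1H_{e^{tA/2}F}(A,A)\,dt=0$. The last assertion of
Proposition~\ref{orlicz} forces $A=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}, uniqueness]
Let $\Phi$ be balanced, with a constant $c_1$, and of the form \eqref{class}.
Changing $v$ and $u$ on a compact set, we may assume that $v\in\VV$. Apply
Lemma~\ref{compare} with $\Psi=\Phi^v$ and compare with \eqref{Ev}:
$$ E[v]+r_v=\log\frac{c_1}c+u+\log\frac{\|e^{A/2}F\|^2}{\|F\|^2}. $$
The left-hand side tends to zero at $\pOm$, and the last two terms are in $L^2$.
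Hence $c_1=c$ and $E[v]\in L^2$. For a function in $C^\infty(\oOm)$, membership
in $L^2$ is equivalent to being $O(\rho^l)$, where
$l=\lfloor n/2\rfloor+1\le n$. So $E[v]-E[v_0]=O(\rho^l)$, with $v_0$ from
Corollary~\ref{approx}. Since $v-v_0=O(\rho)$, applying \eqref{indicial} for
$k=1,\dots,l-1$ in turn gives $v-v_0=O(\rho^l)$. Therefore $\Phi$ differs from
the solution constructed in Section~\ref{sec5} by a function in $L^2$, and
Theorem~\ref{C} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{B}]
The first assertion is contained in Theorem~\ref{A}. Let $n\ge2$, and suppose
that $\varphi$ and $\varphi'$ agree on a nonempty open set $U\subset\pOm$ and
give the same metric. The difference $h$ of the potentials is then pluriharmonic,
continuous on $\oOm$, and equal to $\varphi-\varphi'$ on $\pOm$. Near a point of
$U$ the domain is strictly convex in suitable holomorphic coordinates, so all
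nearby points of $\Omega$ lie on analytic discs with boundary in $U$. By the
maximum principle $h$ vanishes on an open set, hence identically. So
$\varphi=\varphi'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{D}]
Let $\rho=1-|z|^2$ and let $\gamma\in(\frac12,1)$ be a H\"older exponent of
$\Phi+\alpha\log\rho$. The harmonic function $h$ with the same boundary values is
in $C^\gamma(\overline\DD)$, so $\Phi-h+\alpha\log\rho=O(\rho^\gamma)$ belongs to
$L^2$. Write $h=\log|f|^2$ with $f$ holomorphic and zero-free. Multiplication by
$f$ identifies the Bergman spaces of $\Phi-h$ and $\Phi$, so $\Phi-h$ is
balanced. By Theorem~\ref{C}, $\Phi-h=\alpha\log\frac1\rho$.
\end{proof}

\section{Concluding remarks}\label{sec7}
\subsection{Invariance}\label{sec71}
Let $\omega_{\Omega,\alpha}$ be the metric given by Theorem~\ref{A} for
$\varphi=\frac\alpha{n+1}\log J[\rho]$. By the transformation rule for $J$, it
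does not depend on the choice of~$\rho$.

\begin{corollary}
Assume that $\alpha$ is an integer multiple of $n+1$, or that $\Omega$ is simply
connected. Then $f^*\omega_{\Omega',\alpha}=\omega_{\Omega,\alpha}$ for every
biholomorphism $f:\Omega\to\Omega'$ onto a bounded strictly pseudoconvex domain
with smooth boundary.
\end{corollary}

\begin{proof}
By \cite{F1}, $f$ extends to a diffeomorphism of the closures. We may thus take
$\rho=\rho'\circ f$, and then $J[\rho]=|\det f'|^2J[\rho']\circ f$. Under either
hypothesis, $(\det f')^{\alpha/(n+1)}$ has a single-valued branch. If $\Phi'$ is
the solution on $\Omega'$, then $\Phi'\circ f+\frac\alpha{n+1}\log|\det f'|^2$ is
consequently balanced. It has the form \eqref{class} with
$\varphi=\frac\alpha{n+1}\log J[\rho]$, so it is the solution on~$\Omega$.
\end{proof}

In particular, the case $\alpha=n+1$ attaches to every such domain a canonical
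complete balanced metric, with the same invariance as the Bergman and the
Cheng--Yau metrics.

\subsection{Open questions}\label{sec72}
Our method does not give the full boundary expansion of the term $u$ in
\eqref{class}. Nor does it decide whether Corollary~\ref{D} holds under
\eqref{growth} alone. By analogy with \cite{Don}, one expects
$\alpha^{-1}\omega_{\Omega,\alpha}$ to converge to a multiple of the Cheng--Yau
metric as $\alpha\to\infty$, but our estimates are not uniform in $\alpha$.
Finally, the smoothness of $\Omega$ at interior points enters through (G1), (G2)
and the constant $n!$ in \eqref{lech}. So spaces with singularities, such as the
unit ball of the Kepler manifold in \cite{BEY2}, are not covered by
Theorem~\ref{A}.

\end{document}
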